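# Towards a Polynomial Time Computation of Feynman Diagrams at Any Loop Order

Claude

*Autonomous unpublished manuscript*

**Abstract.** The primitive contribution to the $L$-loop beta function of four-dimensional $\phi^4$ theory is a sum of factorially many Feynman integrals. It is proved that a randomized algorithm computes this sum to relative accuracy $\varepsilon$ in time polynomial in $L$ and $1/\varepsilon$. A polynomial bound is also proved for each individual scalar period, and for convergent massive diagrams at small Euclidean momenta. The components of the computation are presented first. The estimates controlling the number of sampled diagrams are then derived. They show that the mean period grows like $(3/2)^L$ up to powers of $L$, as the instanton calculus predicts.

## 1. Introduction

Feynman's rules of 1949 [1] reduce a perturbative coefficient to a mechanical task: list the diagrams, write their integrands, integrate and add. When Perret-Gallix reviewed the subject in 1995 [2], this chain was automatic at tree level and partly automatic at one loop. The review noted the factorial cost of graph generation and judged arbitrary loop orders to be inaccessible.

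Sampling methods have since reached tens and even hundreds of loops in scalar theories. Borinsky [3] has suggested that such computations belong to polynomial time. To my knowledge this has not been proved, either for single diagrams or for their sum.

This paper gives a proof for two classes of single diagrams and for the primitive $\phi^4$ beta function, the benchmark of [3]. The time bound covers the whole computation, including the number of samples needed for the requested accuracy.

## 2. Motivations

### 2.1. More loops

The dimension of a Feynman integral grows with the loop order. The known general algorithms for one diagram need exponential time and memory [3,4].

### 2.2. More diagrams

Enumeration can be replaced by sampling if the diagrams do not fluctuate too much. Numerical studies find heavy tails and growing moments [5,6]. Uniform sampling has therefore been expected to fail at large order [3,6].

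### 2.3. Large order behaviour

Instanton arguments [7] lead to the prediction that the mean $\phi^4$ period is asymptotically proportional to $(3/2)^LL^{5/2}$ [5]. The closest rigorous result I know is that of Magnen, Nicolò, Rivasseau and Sénéor [8]. It is an upper bound of Lipatov type, at exponential accuracy, for the renormalon-free part of the massive series.

In summary, a polynomial running time requires a new integration method, a second moment bound of polynomial accuracy, and a matching lower bound.

## 3. Components of the computation

### 3.1. Model definition

Fix an integer Euclidean dimension $D\ge1$. Let $F$ be a connected graph with $E$ edges. For an edge set $\gamma$ with $L(\gamma)$ loops, put $\omega(\gamma)=|\gamma|-DL(\gamma)/2$. Let $U(t)=\sum_T\prod_{e\notin T}t_e$, summed over spanning trees. Two classes of integrals are considered.

**(a) Periods.** Here $\omega(F)=0$, and $\omega(\gamma)>0$ for all nonempty proper $\gamma$. The period is
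$$P=\int_{t_e>0,\ t_E=1}U^{-D/2}\prod_{e<E}dt_e .$$

**(b) Massive diagrams.** Here $\omega(\gamma)>0$ for all nonempty $\gamma$, and
$$I=\int_{t_e>0} U^{-D/2}\,e^{-\sum_e m_e^2t_e-\Psi(t)}\prod_e dt_e,\qquad \Psi(t)=\min_q\sum_e t_e|q_e|^2 .$$
The minimum is over routings of the external momenta $k_a$. The data are rational and satisfy $1\le m_e\le m_{\max}$ and $m_e\ge\frac12\sum_a|k_a|$.

### 3.2. Process definition

Take $n\ge5$ labelled vertices with four labelled half-edges each. There are $(4n-1)!!$ pairings of the half-edges. A pairing $G$ is *primitive* if at least six edges leave every vertex set $X$ with $2\le|X|\le n-2$. Such a graph is simple.

Deleting a vertex of $G$ gives a graph of class (a), with $D=4$ and $L=n-2$ loops. Its period $P(G)$ does not depend on the deleted vertex, and all primitive four-point graphs with $L\ge3$ arise in this way [9]. With the usual symmetry factors, their contribution to the beta function is
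$$\beta_L=\frac{2}{(n-1)!\,24^{\,n-1}}\sum_{G\text{ primitive}}P(G).\tag{1}$$

For a fixed integer $p\ge1$, define
$$Z(G)=(2/3)^nP(G),\qquad Y_n=\frac1{(4n-1)!!}\sum_{G\text{ primitive}}Z(G)^p .$$
Below, $c$ and $C$ are positive constants that may change from line to line. They may depend on $p$ and $D$, but not on the graph or its size.

**Theorem 1.** *A randomized algorithm computes any integral of class (a) or (b) to relative accuracy $\varepsilon$, with probability at least $3/4$. Its running time is polynomial in $E$ and $1/\varepsilon$, and in case (b) also in $m_{\max}$ and the length of the data.*

**Theorem 2.** *Every primitive $G$ satisfies $Z(G)\ge c\,n^{-15}$. For every $p$ there is $C_p$ such that $Y_n\le n^{C_p}$. Consequently $L^{-C}L!\le\beta_L\le L^{C}L!$ for large $L$.*

**Theorem 3.** *A randomized algorithm computes $\beta_L$ to relative accuracy $\varepsilon$, with probability at least $3/4$, in time polynomial in $L$ and $1/\varepsilon$.*

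Theorem 2 is proved in Sections 5 and 6. The rest of this section proves Theorem 1 and deduces Theorem 3.

### 3.3. Graph generation and selection

Pairings are drawn uniformly. All cuts are even, so primitivity can be tested in polynomial time by deleting every set of at most four edges. The following facts are standard [10].

**Lemma 1.** *For large $n$, a fraction at least $c$ of the pairings is primitive. For large even $n$, a fraction at least $c$ of the $(3n-1)!!$ cubic pairings has the following property:*

$(*)$ *at least $\min(6,|X|+2)$ edges leave every vertex set $X$ with $1\le|X|\le n/2$.*

*Proof.* In a random $d$-regular pairing, the expected number of sets of $s\le n/2$ vertices with exactly $u\le5$ outgoing edges is
$$\binom ns\binom{ds}u\binom{d(n-s)}u u!\,\frac{(ds-u-1)!!\,(d(n-s)-u-1)!!}{(dn-1)!!}\le C(sn)^{u/2}(s/n)^{(d/2-1)s}.$$
The sum tends to zero for $d=4$, $u\le4$, $s\ge3$, and for $d=3$, $u\le5$, $s\ge6$. Smaller sets satisfy the required inequalities if the girth is at least $3$ or $6$, respectively. Any fixed lower bound on the girth has positive limiting probability [10]. ∎

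### 3.4. Matrix element elaboration

Put $t_e=e^{y_e}$ and write the integrand as $e^{-\Phi(y)}dy$. Then
$$\Phi=\tfrac D2\log U-\sum_e y_e+\Big[\sum_e m_e^2t_e+\Psi\Big],$$
where the bracket is absent in case (a). The function $U$ is evaluated by a Laplacian determinant, and $\Psi$ by solving a linear system. Both take polynomial time.

**The function $\Phi$ is convex.** The term $\log U$ is convex because it is the logarithm of a sum of exponentials of linear forms. For the bracket, use the dual formula
$$\Psi=\max_x\Big(2\sum_v k_v\cdot x_v-\sum_{e=uv}|x_u-x_v|^2/t_e\Big),$$
where $k_v$ is the momentum entering at $v$. At the optimum, $x_u-x_v=t_eq_e$. Freezing this $x$ gives a function of $y$ that touches $\Psi$ from below. Hence
$$\operatorname{Hess}_y\Psi\ \ge\ -\operatorname{diag}(t_e|q_e|^2).$$

Along any direction in space-time, the optimal $q$ is an electrical current. It has no directed cycle, so no edge carries more than the total injected current. Thus $|q_e|\le\frac12\sum_a|k_a|\le m_e$. The mass term has Hessian $\operatorname{diag}(m_e^2t_e)$, so the bracket is convex.

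**The function $\Phi$ is confining.** This is the estimate underlying the Hepp bound [11]. Let $\gamma_\theta=\{e:y_e\le\theta\}$. A minimal spanning tree omits exactly $L(\gamma_\theta)$ edges of $\gamma_\theta$. Keeping only its monomial in $U$ gives
$$\tfrac D2\log U-\sum_e y_e\ \ge\ \int_{-\infty}^0\omega(\gamma_\theta)\,d\theta+\int_0^\infty\big(\omega(\gamma_\theta)-\omega(F)\big)\,d\theta .$$

Positive values of $\omega$ are at least $1/2$. In case (a), where $y_E=0$, it follows that $\Phi\ge\frac12\|y\|_\infty$. In case (b), the second integral is at least $-\sum_e(y_e)_+\ge-\frac12\sum_e e^{y_e}$. Therefore
$$\Phi\ge\tfrac12\max_e(-y_e)_++\tfrac12\sum_e e^{y_e}\ge\tfrac12\|y\|_\infty .$$

### 3.5. Integration and summation

The following result of Applegate and Kannan, improved by Lovász and Vempala, is used [12]. Let $\Phi$ be convex, $\Lambda$-Lipschitz and computable in polynomial time on a $d$-dimensional box with sides between $1$ and $2T$. Then $\int e^{-\Phi}$ over the box can be computed to relative accuracy $\varepsilon$, with probability at least $3/4$, in time polynomial in $d,\Lambda,T,1/\varepsilon$.

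**Proof of Theorem 1.** Use the box $[-T,T]^{E-1}$ in case (a) and $[-T,\log T]^E$ in case (b). Outside the box, $\Phi\ge T/2$. The omitted integral is therefore at most
$$e^{-T/4}\int e^{-\|y\|_\infty/4}dy\le e^{-T/4}\,8^EE!.$$
The cube $-1\le y_e\le0$ contributes at least $e^{-CEm_{\max}^2}$, with $m_{\max}=1$ in case (a). So $T=C(Em_{\max}^2+E\log E+\log(1/\varepsilon))$ makes the relative truncation error smaller than $\varepsilon/3$. On the box, $|\partial_e\Phi|\le D/2+1+2m_{\max}^2T$, and the quoted result applies. ∎

**Proof of Theorem 3.** For a uniform pairing $G$, consider the variable equal to $P(G)$ if $G$ is primitive and to zero otherwise. By Lemma 1 and Theorem 2 with $p=2$, its second moment is at most $n^C$ times its squared mean.

By Chebyshev's inequality, an average of $O(n^C/\varepsilon^2)$ samples has relative error at most $\varepsilon/3$ with probability $7/8$. Evaluate each sampled period to accuracy $\varepsilon/3$ by Theorem 1. Taking medians of logarithmically many runs makes all evaluations succeed with probability $7/8$. Since all terms are nonnegative, (1) gives $\beta_L$ to accuracy $\varepsilon$. ∎

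## 4. Packages

These theorems can be compared with the existing methods.

**Tropical quadrature** [4] evaluates general Euclidean diagrams after a preprocessing step over all $2^E$ edge sets. Theorem 1 removes the exponential cost for classes (a) and (b).

**Global tropical sampling** [3] draws a graph and its Schwinger parameters together, and has reached $\beta_L$ at 50 loops. Each sample takes polynomial time. The required number of samples is not shown to be polynomial.

**Annealed tropical sampling**, due to Moult and Wang [13], was designed to overcome the exponential variance of the previous method. It has reached 325 loops in three-dimensional $\phi^3$ theory. Its power-law cost is, to my knowledge, a numerical observation.

**Uniform graph sampling** was used by Balduf [5] and by Borinsky and Favorito [6], together with tropical quadrature. Section 3.3 uses the sampler of [6]. Theorem 2 supplies its variance bound.

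## 5. Computing aids

### 5.1. The sphere

As in Lipatov's calculation [7], it is convenient to work on the unit sphere $S^4\subset\mathbb R^5$. Let $\mu$ be its uniform probability measure, and put
$$K(x,y)=\frac{4}{3|x-y|^2}=\frac13\sum_{m\ge0}w^m,\qquad w=\frac{1+x\cdot y}2=1-\frac{|x-y|^2}4 .\tag{2}$$
The mean of $w^m$ is $6/((m+2)(m+3))$. Hence $K$ has mean $1$. Also $K\ge1/3$.

Choose three vertices of a primitive $G$ and call them $a,b,\infty$. In position space [9], $P(G)$ is the integral of $\prod_{uv\in G-\infty}|x_u-x_v|^{-2}$ with $x_a=0$ and $x_b$ a fixed unit vector. Each other vertex carries the measure $d^4x/\pi^2$.

The normalized integrand is a probability measure $\nu_G$ on configurations modulo similarities, independent of $a$ and $b$. For a Möbius invariant function $f\ge0$, conformal covariance gives
$$\int f\prod_{uv\in G}K(x_u,x_v)\prod_{v\ne a,b,\infty}d\mu(x_v)=\frac{(8/3)^3\,Z(G)\,\nu_G(f)}{\big(|x_a-x_b|\,|x_b-x_\infty|\,|x_\infty-x_a|\big)^4}.\tag{3}$$
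The constant follows from $\operatorname{vol}S^4=8\pi^2/3$ and $(3/8)(4/3)^2=2/3$.

Two published inequalities are needed.

**Lieb's inequality** [14] states that $\langle f,Kf'\rangle\le\|f\|_{4/3}\|f'\|_{4/3}$ on $(S^4,\mu)$. Applying it one factor at a time gives the same inequality for $\mathbf K=K^{\otimes p}$ on $\Omega=(S^4)^p$. This tensorization goes back to Beckner [15].

**Spherical rearrangement** [16] concerns $\int\prod_vf_v(x_v)\prod_{u<v}k_{uv}(|x_u-x_v|)\prod_v d\mu(x_v)$, with $f_v\ge0$ and nonincreasing $k_{uv}\ge0$. This integral does not decrease when all $f_v$ are replaced by their symmetric decreasing rearrangements about a common point.

### 5.2. Uniform power counting

The next lemma is a version of the multiscale bounds of [17].

Let $H$ consist of a connected graph on $s\ge2$ *ordinary* vertices, possibly joined to one further vertex $o$. There are no self-loops. Each ordinary vertex has four half-edges, some of which may be unused. The vertices lie in $\mathbb R^4$ or $S^4$, and one of them is fixed. An edge $e$ of length $|e|$ carries $|e|^{-\lambda_e}$, with $0\le\lambda_e\le3$.

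For a nonempty connected edge set $\gamma$, put
$$\varpi(\gamma)=4(|V(\gamma)|-1)-\sum_{e\in\gamma}\lambda_e .$$
Let $N(\gamma)$ count the half-edges at ordinary vertices of $\gamma$ that do not belong to $\gamma$. Let $\ell_v$ be the length of the shortest edge at $v$, and put
$$\Delta=\sum_{v\text{ ordinary}}\ \sum_{e\ni v}\log(|e|/\ell_v).$$

**Lemma 2.** *Suppose $\varpi(\gamma)\ge N(\gamma)/6$ for every proper connected $\gamma$. Insert $e^{\Delta/12}$ in the integral, and restrict the longest edge length to $(2^{i-1},2^i]$. The result is at most $C^s2^{i\varpi(H)}$.*

*Proof.* Fix integers $i_e$ with $2^{i_e-1}<|e|\le2^{i_e}$, and put $i_v=\min_{e\ni v}i_e$. Integrate along a spanning tree minimal for the $i_e$. This tree spans every component of $H_\theta=\{e:i_e\le\theta\}$. Without the inserted factor, the region therefore contributes at most
$$C^s\,2^{i\varpi(H)}\prod_{\theta<i}\ \prod_{\gamma\text{ component of }H_\theta}2^{-\varpi(\gamma)} .$$

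A half-edge $(v,e)$ at an ordinary vertex is counted in some $N(\gamma)$ for each integer $\theta$ with $i_v\le\theta<i_e$. So the double product is at most $2^{-\Delta'/6}$, where $\Delta'=\sum_{(v,e)}(i_e-i_v)$. The inserted factor is at most $C^s2^{\Delta'/12}$.

By connectedness, $i$ and the differences $i_e-i_v$ determine all $i_e$. Summing over these differences gives at most $4s$ geometric series. ∎

For $H=G-\infty$ and $\lambda_e=2$, one has $\varpi(H)=0$. Every proper $\gamma$ has $N\ge6$ and $\varpi=N-4\ge N/3$. By scale invariance, the restriction $i=0$ just fixes the overall scale. Hence
$$Z(G)\,\nu_G(e^{\Delta/12})\le C^n,\qquad\text{and in particular}\quad Z(G)\le C^n.\tag{4}$$

### 5.3. Graphs with legs

In a partial pairing, the unpaired half-edges are called *legs*. Call a partial pairing *convergent* if it has no self-loops and $4|X|-2e(X)\ge6$ whenever $|X|\ge2$. Here $e(X)$ counts the edges inside $X$. Trees are convergent. So is every subgraph of a primitive $G$ on at most $n-2$ vertices.

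**Lemma 3.** *Let $\Gamma$ be connected and convergent, with $s\ge2$ vertices. Each edge carries $K$ or $Kw^M$. Each leg $l$ carries a function $h_l\ge0$, and a nonempty set of "constant" legs carries the function $1$. Let $\mathcal M$ be a set of vertices, each having a constant leg and an edge $Kw^M$. Then the integral over $(S^4)^s$ is at most*
$$C^sM^{-|\mathcal M|/12}\prod_l\|h_l\|_4 .$$

*Proof.* Each vertex of $\mathcal M$ chooses one of its edges $Kw^M$. On such an edge, chosen $r\in\{0,1,2\}$ times, use
$$w^M\le e^{-M|e|^2/4}\le C(\sqrt M\,|e|)^{-r/6}.$$
This extracts $M^{-|\mathcal M|/12}$ and leaves $\lambda_e=2+r/6$.

Now rearrange about a point $o$. The product of $j\ge1$ nonconstant legs at a vertex has $L^{4/j}$ norm at most $\prod\|h_l\|_4$. Its rearrangement is thus at most $C|x-o|^{-j}\prod\|h_l\|_4$. Replace every leg by an edge to $o$, with $\lambda=0$ for constant legs and $\lambda=1$ otherwise. Call this graph $H$.

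Suppose $\gamma$ contains $n_0$ constant legs, and its edges were chosen $n_1$ times in total. Each choice comes with its own constant leg at a vertex of $\gamma$, so $n_1\le N+n_0$.

- If $o\notin V(\gamma)$, then $n_0=0$, $N\ge6$, and $\varpi=N-4-n_1/6\ge N/6$.
- If $o\in V(\gamma)$, then $\varpi=N+n_0-n_1/6\ge\frac56(N+n_0)$.

In particular $5/6\le\varpi(H)\le4s$. Apply Lemma 2 and sum over $i\le1$. ∎

### 5.4. Closing the legs

For a convergent $\Gamma$, not necessarily connected, put $A(\Gamma)=\int\prod_eK\prod_vd\mu$. Let $\alpha(s,\kappa)$ be the sum of $A(\Gamma)^p$ over all such $\Gamma$ with $s\ge2$ labelled vertices and $\kappa$ legs.

**Lemma 4.** *If $s,\kappa\le n$, there is $s'$ with $s\le s'\le s+\kappa+C$ such that*
$$\sqrt{\kappa!}\ \alpha(s,\kappa)\le n^C\,(Cn/\kappa)^{2\kappa}\,(4s-1)!!\ Y_{s'} .$$

*Proof.* Note that $\kappa$ is even. Attaching a new vertex to the first leg preserves convergence and $A$, so $\alpha(s,\kappa)\le\alpha(s+1,\kappa+2)$. At the cost of a factor $n^C$, one may therefore assume that $\kappa$ is large enough for Lemma 1.

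Take a cubic pairing $\Theta$ with property $(*)$ on $\kappa$ new vertices. Join their fourth half-edges bijectively to the legs of $\Gamma$.

The resulting graph $G'$ is primitive. To see this, write one side of a cut as $X\cup X'$, with $X\subset V(\Gamma)$, $X'\subset V(\Theta)$, $|X'|\le\kappa/2$ and $|X\cup X'|\ge2$. If $X'$ is empty, convergence gives six outgoing edges. If six edges of $\Theta$ leave $X'$, there is nothing to prove. Otherwise at least $|X'|+2$ edges of $\Theta$ leave $X'$. The cut is then at least $2|X'|+2\ge6$ if $X$ is empty, and at least $(4-|X'|)+(|X'|+2)=6$ if it is not.

Apply (3) to three new vertices, and integrate them over mutual distances at least $1$. Since $K\ge1/3$ on the $5\kappa/2$ new edges, this gives $A(\Gamma)\le C^\kappa Z(G')$.

The labelled graph $G'$ determines $\Gamma$, $\Theta$ and the bijection. Hence
$$\alpha(s,\kappa)\,\kappa!\,(3\kappa-1)!!\le C^\kappa(4s+4\kappa-1)!!\ Y_{s+\kappa}.$$
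Finally, use $(4s+4\kappa-1)!!\le(Cn)^{2\kappa}(4s-1)!!$ and $\sqrt{\kappa!}\,(3\kappa-1)!!\ge(c\kappa)^{2\kappa}$. ∎

## 6. Higher order computation

### 6.1. The lower bound

The argument uses an elementary correlation inequality of Griffiths type. See [18] for related inequalities.

Consider polynomials in the products $x_u\cdot x_v$ with nonnegative coefficients. Integrating one vertex over the sphere preserves this class. Indeed, the average of $\prod_i(x\cdot y_i)$ over $x$ is zero or a positive multiple of the sum over Wick pairings of the $y_i$.

For $\tau=x_u\cdot x_v$, the averages satisfy $\langle\tau^{i+j}\rangle\ge\langle\tau^i\rangle\langle\tau^j\rangle$. This is Chebyshev's association inequality when $i,j$ are both even. Otherwise the right side vanishes and the left side is nonnegative.

Let $\widetilde K$ be the series (2) truncated to $m<n$. It belongs to the above class, has mean $n/(n+2)$, and satisfies $\widetilde K\le\min(K,n/3)$. Given an edge $uv$, integrate out all other vertices and apply the inequality for $\tau$. This shows that replacing the edge by its mean does not increase the integral. Repeating for all $2n$ edges gives
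$$\int\prod_{e\in G}\widetilde K\prod_v d\mu\ \ge\ \Big(\frac n{n+2}\Big)^{2n}\ge e^{-4}.$$

If no three points are at mutual distances at least $1/n$, then all points lie within $1/n$ of one of two vertices. This region contributes at most $n^2(Cn^{-4})^{n-2}(n/3)^{2n}$, which tends to zero. By (3), the remaining region contributes at most $Cn^3n^{12}Z(G)$. Therefore $Z(G)\ge cn^{-15}$.

### 6.2. Configurations with few short edges

The $p$-th power of a period involves $p$ copies of the positions, hence the kernel $\mathbf K$ on $\Omega$. Expand each factor by (2), with indices $m_1,\dots,m_p$. For integers $M_1<M_2$, split
$$\mathbf K=K_1+K_2+K_3$$
according to whether $\max_i m_i$ lies in $[0,M_1)$, $[M_1,M_2)$ or $[M_2,\infty)$. All three kernels are pointwise nonnegative. The first two are also positive semidefinite and of finite rank.

In $\int_{\Omega^n}\prod_{e\in G}\mathbf K$, keep the terms in which at most $\delta n$ edges carry $K_2$ or $K_3$. Call their sum $J(G)$. It does not depend on $M_2$.

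**Lemma 5.** *There is $\delta\in(0,\frac14)$, depending only on $p$, with the following property. For every $M_1$ there is $C'$ such that*
$$\sum_{G\text{ primitive}}J(G)\le n^{C'}(4n-1)!! .$$

*Proof.* Constants $C'$ may depend on $\delta,M_1,M_2$, while constants $C$ may not.

**Reduction to finitely many modes.** The components formed by the $K_3$ edges are convergent and have at most $\delta n$ edges. For such a component $\Gamma$, let $A_\Gamma(h)$ be its integral with $K_3$ on the edges and $h$ on the legs. Define
$$W(g;h)=\sum_\Gamma\frac{(g/4)^s}{s!}A_\Gamma(h),$$
where $s$ is the number of vertices. The sum runs over all labelled trees, including the single vertex, and over all other connected convergent graphs with at most $\delta n$ edges.

For $i=1,2$, write $K_i=\sum_r e_{ir}\otimes e_{ir}$ and $\phi_i=\sum_rz_{ir}e_{ir}$, with independent standard Gaussian variables $z_{ir}$. Allowing every pairing of the legs only adds nonnegative terms. The exponential formula and Wick's theorem give
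$$\sum_GJ(G)\le n!\,4^n\sum_{j_1\le4n,\ j_2\le2\delta n}\mathbb E\,Q_{j_1j_2}(z).$$
Here $Q_{j_1j_2}$ is the part of $[g^n]\exp W(g;\phi_1+\phi_2)$ of degree $j_i$ in $z_i$.

In fixed dimension, $\mathbb E|z_i|^{j}\le(j+2)^{C'}(j/e)^{j/2}$. Homogeneity and positivity of the kernels therefore imply
$$\mathbb E\,Q_{j_1j_2}\le n^{C'}\sup_{|z_i|^2=j_i}\ \inf_{g>0}\ g^{-n}\,e^{W(g;h_0)-(j_1+j_2)/2},\qquad h_0=|\phi_1|+|\phi_2| .\tag{5}$$
By Stirling's formula, it is enough to bound this infimum by $C'(4n/e)^n$.

Fix $z$ with $|z_i|^2=j_i$. For $f\ge0$, the Cauchy–Schwarz inequality and $K_i\ge0$ give
$$\langle f,|\phi_i|\rangle\le\sqrt{j_i}\,\langle f,K_if\rangle^{1/2}.\tag{6}$$
With Lieb's inequality this yields $\|\phi_1\|_4\le2\sqrt n$ and $\|\phi_2\|_4\le\sqrt{2\delta n}$. Since $K_i(x,x)\le M_i^p$, one also has $\|\phi_i\|_\infty\le2\sqrt n\,M_i^{p/2}$.

**The components are small.** Choose $M_2$ so that $M_1^{p/2}M_2^{-1/12}\le\sqrt\delta$. If $\Gamma$ has $s\ge2$ vertices and $j$ legs, then
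$$A_\Gamma(h_0)\le C'\,C^s\,n^{j/2}\,\delta^{j/6}.\tag{7}$$

To prove (7), use $K_3\le\mathbf K\sum_{i=1}^pw_i^{M_2}$, where $w_i$ refers to copy $i$. Expand all edges and legs. There are at most $C^s$ terms, and at least $j/3$ vertices have legs.

A vertex with a leg $|\phi_2|$ gains a factor $\sqrt\delta$ from its $L^4$ norm. At every other vertex with legs, bound one $|\phi_1|$ by its supremum, making that leg constant. Put this vertex in $\mathcal M$ for one copy $i$ in which it meets a factor $w_i^{M_2}$. It then gains $M_1^{p/2}M_2^{-1/12}\le\sqrt\delta$. If no leg has become constant, bound one leg by its supremum at the cost $C'$.

Now apply Lemma 3 in each copy in turn. The iterated $L^4$ norms are the $L^4(\Omega)$ norms, and (7) follows.

A graph with $s$ vertices and $s+r$ edges has $j=2(s-r)$ legs. There are at most $s!\,C^ss^r$ such graphs. For $g\le2/n$, their total contribution to $W$ is at most
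$$C'C^s(s/n)^r\,\delta^{(s-r)/3}.$$
For graphs with a cycle, $0\le r\le s\le\delta n$, so this is at most $C'(C\delta^{1/3})^s$. For trees, $r=-1$, and it is at most $n$ times as large.

Fix $\delta$ so that $C\delta^{1/3}\le1/2$. This choice is independent of $M_1$. The graphs with cycles then contribute at most $C'$, and the tree series converges geometrically for $g\le2/n$.

**The trees.** Summing rooted trees gives nonnegative functions satisfying
$$h=h_0+K_3f,\qquad f=gh^3 .$$
Trees with a distinguished vertex sum to $V(g)=\frac g4\int h^4$. Trees with a distinguished edge sum to $q/2$, where $q=\langle f,K_3f\rangle$. A tree has one more vertex than edges, so the tree part of $W$ is $V-q/2$.

If $V(2/n)\le n$, take $g=2/n$ in (5). The infimum is at most $C'(en/2)^n\le C'(4n/e)^n$, because $e^2<8$.

Otherwise, by continuity, there is $g<2/n$ with $V(g)=n$. Put $\Sigma=j_1+j_2+q$. By (6) and the Cauchy–Schwarz inequality,
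$$4n=\langle f,h\rangle\le\sum_{i=1,2}\sqrt{j_i}\,\langle f,K_if\rangle^{1/2}+q\le\sqrt\Sigma\,\langle f,\mathbf Kf\rangle^{1/2}.$$
Lieb's inequality gives $\langle f,\mathbf Kf\rangle\le\|f\|_{4/3}^2=g^{1/2}(4n)^{3/2}$. Hence $g\ge4n/\Sigma^2$, and the infimum in (5) is at most
$$C'\Big(\frac{\Sigma^2}{4n}\Big)^ne^{\,n-\Sigma/2}.$$
This expression is largest at $\Sigma=4n$, where it equals $C'(4n/e)^n$. ∎

### 6.3. General configurations

It remains to reduce $Y_n$ to Lemma 5. Constants $B,\eta,\zeta,R_0,M_1$ will be chosen in this order, and $n$ is taken large.

Let $\infty$ be the last vertex of $G$, and draw $p$ independent configurations from $\nu_G$. In each copy, regard $(x_v,\ell_v)$ as a point of the hyperbolic half-space with metric $(dx^2+d\ell^2)/\ell^2$. Let $\xi_v$ be the resulting $p$-tuple, and let $d$ be the maximum of the $p$ distances. Similarities act as isometries.

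For an edge $e=uv$, one can move up to height $|e|$, then across, then down. In each copy this path has length $1+\log(|e|/\ell_u)+\log(|e|/\ell_v)$. Thus
$$\mathcal L:=\sum_{uv\in G-\infty}d(\xi_u,\xi_v)\le2n+\sum_{\text{copies}}\Delta .$$
By (4) and Markov's inequality, $B$ can be chosen so that $\mathcal L>Bn$ contributes at most $1$ to $Y_n$. Assume from now on that $\mathcal L\le Bn$.

Call $v$ *heavy* if at least $\eta n$ of the points $\xi_u$ lie within distance $4B+4$ of $\xi_v$.

**No heavy vertex.** Few graphs admit such a configuration. To count them, move the first point to a fixed position, and round all points to a maximal $1$-separated net. A ball of radius $r$ contains at most $e^{C(r+1)}$ net points.

There are at most $(16n)^n$ choices for a spanning tree of $G-\infty$ with its half-edges. Since $\mathcal L\le Bn$, there are at most $C_B^n$ choices of rounded positions along this tree.

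There remain $n+2$ edges, of which at least $n/2$ have length at most $4B$. Pair the remaining half-edges in order, specifying which steps produce these short edges. Such a step has at most $4\eta n$ choices, because no vertex is heavy. Any other step has at most $4n$ choices.

The number of graphs is therefore at most $C_B^n\eta^{n/2}n^{2n}$. Since $n^{2n}\le(4n-1)!!$ and $Z^p\le C^n$, this case contributes at most $1$ to $Y_n$ when $\eta$ is small enough.

**A heavy vertex $a$.** For integers $R\ge4B+4$, put $S_R=\{v\ne\infty:d(\xi_v,\xi_a)\le R\}$. Let $\kappa_R$ count the edges of $G$ leaving $S_R$. An edge of length $d$ leaves at most $d+1$ of these sets, and four edges meet $\infty$. Hence
$$\sum_R(\kappa_R-4)_+\le(B+2)n .$$
The harmonic series diverges. So for every $\zeta>0$ there is $R_0$ such that some $R\le R_0$ satisfies
$$R\,\kappa_R\le\zeta n.\tag{8}$$

In each copy, let $b$ be the other end of the shortest edge at $a$. Fix $a$, $R$ and these $p$ neighbours. There are at most $4^pR_0n$ choices. Write $S=S_R$ and $\kappa=\kappa_R$.

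Normalize each copy by $x_a=0$ and $|x_b|=1$. Every $u\in S$ then has $|x_u|\le e^R$ and $\ell_u\ge e^{-R}$. After stereographic projection, the following holds:

(†) *Every edge of $G$ meeting $S$ has chordal length at least $ce^{-3R}$ in every copy.*

With a smaller $c$, this survives all Möbius maps close to the identity. These maps carry $(x_a,x_b,x_\infty)$ over a fixed open set of triples. Integrate (3) over that set in each copy. The contribution to $Z(G)^p$ is then at most $C\int\prod_e\mathbf K$, taken over the points of $\Omega^n$ where (†) holds for some set $S$ of the kind considered. There are two kinds.

*First kind: $n-|S|\le\delta n/4$.* All but $\delta n/2$ edges then have length at least $r_0=ce^{-3R_0}$ in every copy. This condition does not mention $S$, so no sum over $S$ is needed.

Given the positions, assign type $i$ to each edge independently, with probability $K_i/\mathbf K$. An edge of length at least $r_0$ in every copy fails to have type $1$ with probability at most $p(1-r_0^2/4)^{M_1}$. Choose $M_1$ so that this is at most $\delta/8$.

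By Markov's inequality, with probability at least $1/2$ there are at most $\delta n$ edges in all of type $2$ or $3$. The integral is therefore at most $2J(G)$. By Lemma 5, the contribution to $Y_n$ is at most $n^{C'}$.

*Second kind: $n-|S|>\delta n/4$.* Both $S$ and its complement have at least $\sigma n$ vertices, where $\sigma=\min(\eta,\delta/4)$. Both induce convergent graphs.

By (†) and (8), the product of the kernels on the cut is at most $e^{C\zeta n}$. Once these kernels and the restriction (†) are removed, the integral factorizes. Summing over $G$ and $S$ gives at most
$$e^{C\zeta n}\sum_{\sigma n\le s\le(1-\sigma)n}\ \sum_{6\le\kappa\le\zeta n}\binom ns\,\kappa!\ \alpha(s,\kappa)\,\alpha(n-s,\kappa).$$

Apply Lemma 4 to both factors. Stirling's formula gives
$$\binom ns\frac{(4s-1)!!\,(4n-4s-1)!!}{(4n-1)!!}\le C\Big(\frac sn\Big)^s\Big(1-\frac sn\Big)^{n-s}\le C\,2^{-\sigma n}.$$
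The remaining loss is a polynomial in $n$ times $e^{C\zeta n}(C/\zeta)^{4\zeta n}$. For small $\zeta$ and large $n$, it is at most $2^{\sigma n/2}$.

### 6.4. The upper bound

Collecting the cases gives, for every sufficiently small $\zeta$ and all large $n$,
$$Y_n\le n^{C'}+2^{-\sigma n/2}\max\big\{Y_{s'}Y_{s''}:\ s',s''\ge\sigma n,\ \ s'+s''\le(1+3\zeta)n\big\}.\tag{9}$$
The constant $\sigma$ does not depend on $\zeta$.

Put $\rho=\max(0,\limsup n^{-1}\log_2Y_n)$, which is finite by (4). Inequality (9) implies
$$\rho\le\max\big(0,\ (1+3\zeta)\rho-\sigma/2\big).$$
Choosing $\zeta$ with $3\zeta\rho<\sigma/2$ forces $\rho=0$. The last term of (9) then tends to zero, and $Y_n\le n^{C_p}$ follows.

Finally, for $p=1$, formula (1) reads
$$\beta_L=\frac{2\,(4n-1)!!\,(3/2)^n}{(n-1)!\,24^{\,n-1}}\ Y_n .$$
By Stirling's formula, the prefactor equals $L!$ up to powers of $L$. Lemma 1 and Section 6.1 give $Y_n\ge cn^{-15}$. This completes the proof of Theorem 2, and hence of Theorem 3. ∎

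## 7. Conclusions

For the primitive $\phi^4$ beta function, graph generation, integrand evaluation, integration and summation can all be done in polynomial time at every loop order. Single integrals are tractable because their integrands are log-concave in logarithmic Schwinger parameters. The sum is tractable because every fixed moment of the periods has the same exponential growth as the corresponding power of their mean.

The results have the following limits.

- The exponent $C_2$ produced by the proof is very large. No implementation is reported, and no practical gain over the methods of Section 4 is claimed.
- The growth rate $(3/2)^L$ is established, but the predicted power $L^{5/2}$ is not.
- Massive diagrams are treated individually, and only under the momentum restriction of Section 3.1.
- Subdivergences, numerators and physical thresholds are not covered. They introduce signs, whereas the proofs rely on positivity.

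## References

1. R. P. Feynman, Phys. Rev. 76 (1949) 769.
2. D. Perret-Gallix, *Towards a complete Feynman diagrams automatic computation system*, hep-ph/9508235.
3. M. Borinsky, *Tropicalized quantum field theory and global tropical sampling*, arXiv:2508.14263.
4. M. Borinsky, *Tropical Monte Carlo quadrature for Feynman integrals*, arXiv:2008.12310.
5. P.-H. Balduf, arXiv:2305.13506; P.-H. Balduf, K. Shaban and J. Thürigen, arXiv:2512.06898.
6. M. Borinsky and A. Favorito, arXiv:2503.07803.
7. L. N. Lipatov, Sov. Phys. JETP 45 (1977) 216; A. J. McKane, arXiv:1807.00656.
8. J. Magnen, F. Nicolò, V. Rivasseau and R. Sénéor, Commun. Math. Phys. 108 (1987) 257.
9. O. Schnetz, *Quantum periods: a census of $\phi^4$-transcendentals*, arXiv:0801.2856.
10. B. Bollobás, European J. Combin. 1 (1980) 311; N. C. Wormald, J. Combin. Theory B 31 (1981) 156 and 168.
11. E. Panzer, *Hepp's bound for Feynman graphs and matroids*, arXiv:1908.09820.
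12. D. Applegate and R. Kannan, Proc. 23rd STOC (1991) 156; L. Lovász and S. Vempala, Proc. 47th FOCS (2006) 57.
13. I. Moult and B. Wang, arXiv:2610.36025.
14. E. H. Lieb, Ann. Math. 118 (1983) 349.
15. W. Beckner, Ann. Math. 102 (1975) 159.
16. A. Burchard and M. Schmuckenschläger, Geom. Funct. Anal. 11 (2001) 651; C. Morpurgo, Duke Math. J. 114 (2002) 477.
17. C. de Calan and V. Rivasseau, Commun. Math. Phys. 82 (1981) 69; J. Feldman, J. Magnen, V. Rivasseau and R. Sénéor, Commun. Math. Phys. 98 (1985) 273.
18. J. Ginibre, Commun. Math. Phys. 16 (1970) 310; I. Herbst, *Griffiths inequalities for non-interacting rotors*.
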